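\documentclass[11pt]{amsart}
\usepackage{amssymb,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\tr}{\operatorname{tr}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Jac}{\operatorname{Jac}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\HH}{\mathbb H}
\newcommand{\RR}{\mathbb R}

\begin{document}

\title{$L^2$ Curvature and Lower Bounds for the Renormalized Volume
of AHE Metrics on 4-Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
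The Chern-Gauss-Bonnet formula bounds the renormalized volume $V$ of an
asymptotically hyperbolic Einstein 4-manifold $M$ from above. We bound it
from below. If $M$ maps to a convex cocompact hyperbolic manifold $N$ with
degree $k$, conformally at infinity, then $\chi(M)-k\chi(N)$ is the sum of
the Weyl energy and a non-negative volume defect. Hence the hyperbolic metric
is the only Einstein metric on $N$ with its conformal infinity. For arbitrary
conformal infinity, we obtain a lower bound for $V$ of optimal order,
independent of the topology of $M$.
\end{abstract}

\maketitle
\setcounter{section}{-1}

\section{Introduction.}

Let $M$ be the interior of a compact, connected, oriented 4-manifold $\bar M$
with non-empty, possibly disconnected, boundary. A metric $g$ on $M$ is
\emph{conformally compact} if $\rho^2g$ extends to a smooth metric on $\bar M$
for some defining function $\rho$ of $\partial M$. The induced conformal class
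$[\gamma]$ on $\partial M$ is the \emph{conformal infinity}. If also
$Ric=-3g$, then $g$ is \emph{asymptotically hyperbolic Einstein} (AHE). For
such metrics Anderson \cite{A1} proved
\begin{equation}\label{GB}
\frac1{8\pi^2}\int_M|W|^2=\chi(M)-\frac3{4\pi^2}V .
\end{equation}
Here $V$ is the renormalized volume, c.f.\ \eqref{volexp}, and the Weyl
curvature $W$ is normed as an operator on 2-forms. We assume smoothness of the
compactification throughout. For AHE metrics with smooth conformal infinity
this is no restriction \cite{CDLS}.

The formula gives $V\le\frac{4\pi^2}3\chi(M)$. It has been extended to all even
dimensions \cite{Al,CQY2,CKLTY}, and the upper bound has been sharpened under
positivity assumptions on $[\gamma]$, c.f.\ \cite{CQY,GMT}. However, $V$ may
have either sign, and \eqref{GB} controls the curvature only when $V$ is known
to be bounded \emph{below}. This paper is about such lower bounds.

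Our main result replaces $V$ in \eqref{GB} by a topological term and a
convergent integral of definite sign. Let $N=\HH^4/\Gamma$ be an oriented
convex cocompact hyperbolic manifold with non-empty domain of discontinuity
$\Omega\subset S^3$. Thus $\bar N=(\HH^4\cup\Omega)/\Gamma$ is compact and $N$
is AHE.

\begin{theorem}\label{T1}
Let $(M,g)$ be AHE. Let $\Phi:\bar M\to\bar N$ be a continuous map which
restricts to an orientation preserving, conformal, $k$-sheeted covering
$\partial M\to\partial N$. Then there is a smooth map $F:M\to N$, with the
same boundary values as $\Phi$, such that $|\Jac F|\le1$ and
\begin{equation}\label{main}
\frac1{8\pi^2}\int_M|W|^2+\frac3{4\pi^2}\int_M(1-\Jac F)=\chi(M)-k\chi(N).
\end{equation}
In particular
\begin{equation}\label{twosided}
\frac{4\pi^2}3\,k\chi(N)\ \le\ V\ \le\ \frac{4\pi^2}3\,\chi(M).
\end{equation}
Equality holds on the left if and only if $F$ is a Riemannian covering.
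\end{theorem}

Both terms on the left of \eqref{main} are non-negative, and this leads to
global uniqueness. Below, $\tau$ denotes the signature.

\begin{corollary}\label{C}
{\rm(i)} If $k=1$ in Theorem \ref{T1}, then
\[
\chi(M)-\chi(N)\ge\tfrac32|\tau(M)-\tau(N)|,
\]
and $\chi(M)=\chi(N)$ only if $F$ is an isometry. In particular, up to
isometry, the hyperbolic metric is the only AHE metric on $N$ with its
conformal infinity.

{\rm(ii)} For every $L>0$, an AHE manifold with conformal infinity
$S^1(L)\times S^2(1)$ and infinite fundamental group is isometric to
$\HH^4/\mathbb Z$.
\end{corollary}

The second result concerns arbitrary conformal infinities. Call $\gamma$
\emph{$\ell$-regular} if each point of $\partial M$ is the center of a chart,
onto a Euclidean ball of radius $\ell$, in which
$\frac12\delta_{ij}\le\gamma_{ij}\le2\delta_{ij}$ and
$\ell^m|\partial^m\gamma_{ij}|\le1$ for $1\le m\le6$. Every $\gamma$ is
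$\ell$-regular for some $\ell>0$.

\begin{theorem}\label{T2}
There is an absolute constant $C$ such that, if $(M,g)$ is AHE and its
conformal infinity contains an $\ell$-regular metric $\gamma$, then
\begin{equation}\label{general}
V\ge-C\,\ell^{-3}\vol_\gamma\partial M,\qquad\text{and so}\qquad
\int_M|W|^2\le8\pi^2\chi(M)+6C\,\ell^{-3}\vol_\gamma\partial M .
\end{equation}
\end{theorem}

The order of this bound is optimal, c.f.\ Remark \ref{ex}; we do not determine
the best $C$. Both lower bounds require less than the Einstein equation. Call a
conformally compact metric \emph{admissible} if $Ric\ge-3g$ and
$|Ric+3g|_g=O(\rho^4)$. We prove the lower bounds for $V$ in \eqref{twosided}
and \eqref{general}, and the equality statement, for all admissible metrics.

\medskip

Theorem \ref{T1} is an infinite volume counterpart of the volume and Einstein
rigidity theorems of Besson-Courtois-Gallot \cite{BCG} for closed manifolds.
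The earlier comparison theorems for renormalized volume known to us assume only
a lower bound on scalar curvature, but they are perturbative \cite{HJS} or
3-dimensional \cite{BC,Mc}. Uniqueness of the filling is known for $N=\HH^4$,
c.f.\ \cite{DJ,LQS}. For $S^1(L)\times S^2(1)$, Chang-Yang-Zhang \cite{CYZ}
prove it if the filling has non-positive curvature or small Weyl energy, or if
$L$ is large. Anderson \cite{A2} treats highly symmetric boundaries by
extending Killing fields into $M$. Corollary \ref{C}(i) uses no symmetry and no
assumption on the curvature or on the Yamabe constant of $\partial N$.

Regarding Theorem \ref{T2}, a bound on $\int|W|^2$ in terms of the topology of
$M$ and the $C^{4,\alpha}$ norm of $\gamma$ is stated in
\cite[Prop.\ 5.1]{A2}, where it is derived from uniform control of the
compactification in a collar. Such a bound is a hypothesis of the compactness
theorem in \cite{CG}. It is proved in \cite{Lo} on the ball, for boundary
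metrics of positive scalar curvature. We therefore do not claim boundedness on
a fixed manifold as new. Theorem \ref{T2} adds the explicit, scale invariant
and topology-free estimate for $V$, and its validity under a lower Ricci bound
in the interior.

The map $F$ is a barycenter map in the sense of \cite{DE,BCG}, formed from the
harmonic measures of $M$, and the Jacobian estimate is that of \cite{BCG}. Two
further points are needed. First, moving the level set $\{\rho=\epsilon\}$ a
distance $\epsilon^3$ changes the enclosed volume by a definite amount, so $F$
must be located to order $o(\rho^3)$; this is done in \S3. Second, in Theorem
\ref{T2} there is no target manifold. In \S2 we construct substitutes for
Busemann functions on a collar, with errors which cost only $O(\rho^4)$ in the
Jacobian. The theorems are proved in \S4.

\section{Harmonic Measure and the Sobolev Inequality.}

From now on $g$ is admissible. Each $\gamma$ in the conformal infinity
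determines a special defining function $\rho$ near $\partial M$, for which
\begin{equation}\label{FG}
g=\rho^{-2}(d\rho^2+g_\rho),\qquad
g_\rho=\gamma-\rho^2P+\rho^3g_{(3)}+O(\rho^4),\qquad\tr_\gamma g_{(3)}=0 .
\end{equation}
Here $P=Ric_\gamma-\frac14s_\gamma\gamma$. Put $J=\tr P$, $r=-\log\rho$ and
$M_\epsilon=M\setminus\{\rho<\epsilon\}$. Then
\begin{equation}\label{volexp}
\vol M_\epsilon=\frac1{3\epsilon^3}\vol_\gamma\partial M
-\frac1{2\epsilon}\int_{\partial M}J+V+o(1),
\end{equation}
and $V$ does not depend on $\gamma$. These facts are proved in \cite{Gr}, by
computations which use the Einstein equation only modulo $O(\rho^4)$. With
$D=\rho\partial_\rho$,
\begin{equation}\label{lap}
\Delta=D^2-3D+(-J\rho^2+O(\rho^4))D+\rho^2\Delta_{g_\rho},\qquad
\Delta\rho^a=a(a-3)\rho^a+O(\rho^{a+2}).
\end{equation}
After rescaling $\gamma$ by a constant, we assume that it is 1-regular. A
constant is \emph{universal} if it is independent of $M$, $g$ and such
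$\gamma$.

We use the following standard facts, c.f.\ \cite{MM,GZ}. Each
$\psi\in C^0(\partial M)$ has a unique harmonic extension
$\cH\psi\in C^0(\bar M)$, and $\cH\psi(x)=\int\psi\,d\mu_x$ for a probability
measure $\mu_x$. Brownian motion started at $x$ converges almost surely to a
point of $\partial M$, with law $\mu_x$. The Green function $G=G(x,\cdot)$ is
$\rho^3$ times a function smooth up to $\partial M$. If $G_0$ is the boundary
value of that function, then $\mu_x=3G_0\,dv_\gamma$. Comparison with the
subharmonic function $\rho^3+\rho^{7/2}$ shows that $G_0>0$.

By \cite[Lemma 2.1]{LW}, a positive harmonic function $h$ on a complete
4-manifold with $Ric\ge-3g$ satisfies $|\nabla h|\le3h$. Apply this to
$x\mapsto\mu_x(E)$ for Borel sets $E$. The Radon-Nikodym theorem then gives a
function $X:\partial M\to T_xM$ with
\begin{equation}\label{X}
\nabla_x\int\psi\,d\mu_x=\int\psi X\,d\mu_x,\qquad|X|\le3 .
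\end{equation}

The next two lemmas adapt an argument which is known for the distance function
in place of $G$, c.f.\ \cite{DJ,LQS,CG,Lo,MWYZ}. The gradient estimate in the
first proof is of the type found in \cite{Co,MRS}.

\begin{lemma}\label{sub}
Write $\mu_x=\frac4{\pi^2}\phi^6dv_\gamma$ with $\phi>0$. Then
$-\Delta_\gamma\phi+\frac12J\phi\le3\phi^5$.
\end{lemma}

\begin{proof}
Let $G_{\HH}(s)=\frac1{2\pi^2}\int_s^\infty\sinh^{-3}$, and define $\sigma$ on
$M\setminus\{x\}$ by $G=G_{\HH}(\sigma)$. With $q=|\nabla\sigma|^2$ we have
$\Delta\sigma=3q\coth\sigma$. The asymptotics of $G$ show that $q\to1$ at $x$
and at $\partial M$. At a positive interior maximum of $q$ we have
$\nabla^2\sigma(\nabla\sigma,\cdot)=0$, so
$|\nabla^2\sigma|^2\ge\frac13(\Delta\sigma)^2$. Bochner's formula there gives
\[
0\ge3q^2\coth^2\sigma-3q^2\sinh^{-2}\sigma-3q=3q(q-1).
\]
Hence $q\le1$ everywhere. Now
$|G_{\HH}'|/G_{\HH}=3+\frac{18}5e^{-2\sigma}+O(e^{-4\sigma})$, and
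$e^{-2\sigma}=\rho^2\phi^4+o(\rho^2)$. Therefore
\[
|\nabla\log G|^2\le9+\tfrac{108}5\rho^2\phi^4+o(\rho^2).
\]
On the other hand, \eqref{lap} gives $G=\rho^3(G_0+\rho^2G_2+O(\rho^3))$ with
$10G_2=3JG_0-\Delta_\gamma G_0$. Thus
\[
|\nabla\log G|^2
=9+\rho^2\Big(12\frac{G_2}{G_0}+|\nabla\log G_0|_\gamma^2\Big)+o(\rho^2)
=9+\rho^2\Big(\frac{18}5J-\frac{36}5\frac{\Delta_\gamma\phi}\phi\Big)+o(\rho^2).
\]
The lemma follows by comparing the coefficients of $\rho^2$.
\end{proof}

\begin{lemma}\label{split}
There are universal constants $L_0>1$ and $s_0>0$ such that, for all $x\in M$,
$\xi\in\partial M$ and $s\le s_0$,
\[
\mu_x(B(\xi,s))\ge\tfrac14\quad\Longrightarrow\quad
\mu_x(B(\xi,L_0s))\ge\tfrac9{10}.
\]
\end{lemma}

\begin{proof}
The sharp constant in $\|\nabla f\|_2^2\ge c_S\|f\|_6^2$ on $\RR^3$ is
$c_S=3(\pi^2/4)^{2/3}$. On $\gamma$-balls of a small universal radius, the
inequality holds for compactly supported $f$ with constant $0.99\,c_S$.

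Let $\zeta$ be the logarithmic cutoff equal to $1$ on $B(\xi,s)$ and to $0$
outside $B(\xi,L_0s)$. Then $\|\nabla\zeta\|_3^3\le C(\log L_0)^{-2}$. Put
$m=\mu_x(B(\xi,L_0s))$. By Lemma \ref{sub} and H\"older's inequality,
\begin{align*}
0.99\,c_S\|\zeta\phi\|_6^2&\le\int|\nabla(\zeta\phi)|^2
=-\int\zeta^2\phi\Delta_\gamma\phi+\int|\nabla\zeta|^2\phi^2\\
&\le\big(c_Sm^{2/3}+C(L_0s)^2\big)\|\zeta\phi\|_6^2+C(\log L_0)^{-4/3}.
\end{align*}
By hypothesis $\|\zeta\phi\|_6^6\ge\pi^2/16$. Choosing $L_0$ large and then
$s_0$ small, we get $m^{2/3}\ge0.97$.
\end{proof}

We also record the linear algebra of \cite{BCG}. Let $\mu$ be a probability
measure and let $\theta,X$ be bounded $\RR^4$-valued functions with $|X|\le3$.
Put $H=\int\theta\otimes\theta\,d\mu$, $H_X=\int X\otimes X\,d\mu$ and
$S=\int\theta\otimes X\,d\mu$. By the Cauchy-Schwarz inequality,
$S=H^{1/2}KH_X^{1/2}$ with $\|K\|\le1$. Since $\tr H_X\le9$,
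\begin{equation}\label{CS}
|\det S|\le\tfrac{81}{16}(\det H)^{1/2}.
\end{equation}
If $H=\frac14\Id$ and equality holds, then $H_X=\frac94\Id$ and $K$ is
orthogonal, so $\frac43S$ is orthogonal.

By \cite[Appendix B]{BCG}, a symmetric $4\times4$ matrix with $0\le H<\Id$ and
$\tr H=1$ satisfies
\begin{equation}\label{BCG}
\Lambda(H):=\frac{81}{16}\,\frac{(\det H)^{1/2}}{\det(\Id-H)}\le1,
\end{equation}
with equality only for $H=\frac14\Id$. Near this matrix,
$\log\Lambda=-\frac{28}9|H-\frac14\Id|^2+O(|H-\frac14\Id|^3)$. By compactness,
for each $\kappa>0$ there is then a $c>0$ such that
\begin{equation}\label{BCG2}
\Lambda(H)\le\exp\big(-c|H-\tfrac14\Id|^2\big)\qquad\text{if }H\le(1-\kappa)\Id .
\end{equation}

\section{Busemann Functions on a Collar.}

On $\cC=\partial M\times(0,\rho_*)$, with $\rho_*$ small, consider the metric
\[
g_0=\rho^{-2}(d\rho^2+\gamma_\rho),\qquad
\gamma_\rho=\gamma\big((1-\tfrac12\rho^2P)\,\cdot\,,(1-\tfrac12\rho^2P)\,\cdot\,\big).
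\]
It depends only on $\gamma$, and \eqref{lap} holds for it. Any hyperbolic AHE
metric has exactly this form near infinity, by \eqref{FG} and the Jacobi
equation. In the upper half-space model, the Busemann function of
$\xi\in\RR^3$ is $\log(|p-\xi|^2/\rho+\rho)$. We imitate this formula.

For a function $f$ on $\partial M$, set
\[
\alpha=\tfrac16(\Delta f+Jf),\quad T=\nabla^2f+fP-2\alpha\gamma,\quad
\beta=d\alpha+\tfrac12P(\nabla f),\quad I=|\nabla f|^2-4f\alpha .
\]
These expressions are familiar from tractor calculus \cite{BEG}. The Bianchi
identity $\dv P=dJ$ gives $\dv T=4\beta$. Where $f>0$, the trace-free Ricci
curvature of $f^{-2}\gamma$ is $T/f$, and its scalar curvature is $-6I$. Hence
the change $(\gamma,f)\mapsto(e^{2\omega}\gamma,e^\omega f)$ sends $(T,I)$ to
$(e^\omega T,I)$.

Write $d(p,\xi)=\min(1,\dist_\gamma(p,\xi))$, and $d=d(\cdot,\xi)$. A
\emph{standard family} is a smooth function
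$(p,\xi)\mapsto f_\xi(p)$ on $\partial M\times\partial M$ such that each
$f=f_\xi$ has the same 3-jet at $\xi$ as $d^2$, and
\begin{equation}\label{std}
\begin{gathered}
f\ge cd^2,\qquad\|f\|_{C^6}\le C,\qquad T=O(d^3),\qquad I=O(d^6),\\
\beta=O(d^2),\qquad\beta(\nabla f)=O(d^4),\qquad\dv\beta=O(d^2).
\end{gathered}
\end{equation}

\begin{lemma}\label{family}
There is a standard family for which the constants in \eqref{std} are
universal.
\end{lemma}

\begin{proof}
We use conformal normal coordinates to third order, c.f.\ \cite{LP}. In normal
coordinates $x$ at $\xi$ put
$\omega=\frac12P_{ij}x^ix^j+\frac16\nabla_kP_{ij}x^ix^jx^k$, with coefficients
evaluated at $\xi$. Let $\gamma'=e^{2\omega}\gamma$. Then $P'$ and the total
symmetrization of $\nabla'P'$ vanish at $\xi$, and so does $dJ'$, by the
Bianchi identity. In $\gamma'$-normal coordinates, therefore, the curvature is
$O(d)$, and
\[
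P'(x,x)=O(d^4),\qquad J'=O(d^2),\qquad\det\gamma'=1+O(d^4).
\]
For $f'=\dist_{\gamma'}(\cdot,\xi)^2$ this gives $|\nabla f'|^2=4f'$,
$\nabla^2f'=2\gamma'+O(d^3)$ and $\alpha'=1+O(d^4)$. The five vanishing
conditions in \eqref{std} follow for $(\gamma',f')$. For the last one, use
\[
\dv\beta'=\Delta\alpha'+\tfrac12dJ'(\nabla f')
+\tfrac12\langle P',\nabla^2f'\rangle=J'+O(d^2).
\]

Now put $f=e^{-\omega}f'$. The conditions on $T$ and $I$ carry over to
$(\gamma,f)$ by covariance. Since $\omega=O(d^2)$, $T=O(d^3)$ and
$4\beta=\dv T$, the form $\beta-\beta'$ vanishes to order $4$ at $\xi$. So the
conditions on $\beta$ carry over as well.

The vanishing conditions involve only the 5-jet of $f$ at $\xi$. This jet
depends smoothly on $\xi$, and is determined by the 3-jet of $\gamma$. Realize
it by Taylor polynomials in the regular charts, glued by a partition of unity
in $\xi$, and interpolate to the constant $1$ outside a small ball of universal
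radius. Then $f$ is universally bounded in $C^6$, $\alpha$ and $T$ in $C^4$,
$\beta$ in $C^3$, and $\dv\beta$ in $C^2$. Taylor's theorem, together with
$f=O(d^2)$ and $\nabla f=O(d)$, makes all the constants universal.
\end{proof}

Fix a standard family and a number $\lambda\ge0$. On $\cC$ define
\[
u_\xi=\frac{f}\rho+\rho a,\qquad a=\alpha+\lambda f^2,\qquad
b_\xi=\log u_\xi,\qquad\nu=\rho+d .
\]
As $a=1+O(d^2)$, the function $U=\rho u=f+\rho^2a$ is comparable to $\nu^2$
when $\rho_*$ is small. For the rest of this section, $\rho_*$ and all
constants depend only on $\lambda$ and on the constants in \eqref{std}.
Derivatives of $u$ and $b$ are taken with respect to $g_0$.

\begin{lemma}\label{bus}
The functions $b=b_\xi$ satisfy
\begin{gather}
\nabla^2b=g_0-db\otimes db+O(\rho^2),\label{b1}\\
|\nabla b|^2=1+O(\rho^2\nu^2),\qquad\Delta b=3+O(\rho^2\nu^2),\qquad
\nabla b=\nabla r+O(\rho/\nu).\label{b2}
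\end{gather}
If $\xi=\exp_p(\rho v)$ lies in a fixed small ball about $p$, then at
$(p,\rho)$, regarding $v$ as a horizontal vector of $g_0$-length $|v|$,
\begin{equation}\label{b3}
\nabla b=\frac{(|v|^2-1)\nabla r-2v}{1+|v|^2}+O(\rho).
\end{equation}
Finally, if $\lambda$ is so large that $|I|\le\lambda f^3$, then
\begin{equation}\label{b4}
\Delta b\ge\tfrac32(1+|\nabla b|^2)-C\rho^4 .
\end{equation}
\end{lemma}

\begin{proof}
The last estimate in \eqref{b2}, and \eqref{b3}, follow by differentiating
$b=r+\log U$, using $f=d^2+O(d^4)$ and
$\nabla f=-2\exp_p^{-1}\xi+O(d^3)$.

Put $\beta_\lambda=da+\frac12P(\nabla f)=\beta+2\lambda f\,df$. The level sets
of $r$ have shape operator $1+\rho^2P+O(\rho^4)$. In a $g_0$-orthonormal frame,
the radial, mixed and tangential parts of $\nabla^2u-ug_0$ are therefore
\[
0,\qquad-2\rho^2\beta_\lambda+O(\rho^4),\qquad
\rho(T-2\lambda f^2\gamma)+O(\rho^3).
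\]
Each is $O(\rho\nu^2)=O(\rho^2u)$, which gives \eqref{b1}.

We need the trace more accurately. We have
$\Delta_{\gamma_\rho}f=\Delta f+\rho^2(\langle P,\nabla^2f\rangle
+\frac12dJ(\nabla f))+O(\rho^4)$. So \eqref{lap} gives
\[
\Delta u-4u=-6\lambda\rho f^2+\rho^3\big(\Delta a-Ja
+\langle P,\nabla^2f\rangle+\tfrac12dJ(\nabla f)\big)+O(\rho^3\nu^2).
\]
The bracket equals $\dv\beta+\frac12\langle P,T-fP\rangle+O(d^2)$, which is
$O(d^2)$. Hence
\begin{equation}\label{e1}
\frac{\Delta u-4u}u=-\frac{6\lambda\rho^2f^2}U+O(\rho^4)
=-\frac{6\lambda\rho^2f^3}{U^2}+O(\rho^4).
\end{equation}
Next let $\tilde\beta=(1-\frac12\rho^2P)^{-1}\beta_\lambda$. Then
\[
|\nabla u|^2-u^2=-4fa+|df+\rho^2da|^2_{\gamma_\rho}
=I-4\lambda f^3+2\rho^2\tilde\beta(\nabla f)+\rho^4|\tilde\beta|^2 .
\]
By \eqref{std}, the last two terms are $O(\rho^2\nu^4)$. Hence
\begin{equation}\label{e2}
|\nabla b|^2-1=\frac{\rho^2(I-4\lambda f^3)}{U^2}+O(\rho^4).
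\end{equation}
Since $\Delta b=\Delta u/u-|\nabla b|^2$, the first two estimates in \eqref{b2}
follow from \eqref{e1} and \eqref{e2}. So does
\[
\Delta b-\tfrac32(1+|\nabla b|^2)
=\frac{\rho^2(4\lambda f^3-\frac52I)}{U^2}+O(\rho^4),
\]
which gives \eqref{b4}.
\end{proof}

For $x\in M$ and $y\in\cC$, define
\[
\cB_x(y)=\int_{\partial M}b_\xi(y)\,d\mu_x(\xi).
\]
This is smooth in $(x,y)$. Call $y$ \emph{balanced} for $x$ if
$|\nabla\cB_x(y)|\le\frac1{10}$. The error in \eqref{b1} could destroy the
convexity of $\cB_x$ if $\mu_x$ were concentrated near two points. Lemma
\ref{split} prevents this.

\begin{lemma}\label{convex}
There are $\rho_0,\kappa>0$ and $R\ge1$ with the following property. Suppose
$y$ is balanced for $x$ and $\rho(y)\le\rho_0$. Then
$\nabla^2\cB_x\ge\kappa g_0$ on the $g_0$-ball $B(y,R)\Subset\cC$, and this
ball contains every point of $\{\rho\le\rho_0\}$ which is balanced for $x$.
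\end{lemma}

\begin{proof}
Let $y=(p,\rho)$ and $\mu=\mu_x$. Here $o(1)$ denotes terms which tend to zero
with $\rho_0$. By \eqref{b2} and \eqref{b3},
$\langle\nabla b_\xi,\nabla r\rangle$ is at least $-1-o(1)$ on $B(p,2\rho)$,
and at least $\frac35-o(1)$ elsewhere. As $y$ is balanced,
$\mu(B(p,2\rho))\ge\frac5{16}-o(1)>\frac14$. By Lemma \ref{split},
\begin{equation}\label{m1}
\mu(B(p,2L_0\rho))\ge\tfrac9{10}.
\end{equation}
For a small fixed $\eta>0$, no ball of radius $\eta\rho$ has mass at least
$\frac9{10}$. Indeed, on such a ball $\nabla b_\xi(y)$ would lie within
$C\eta+o(1)$ of a fixed unit vector, and $y$ would not be balanced. By Lemma
\ref{split} again,
\begin{equation}\label{m2}
\text{every ball of radius $\eta\rho/L_0$ has mass less than $\tfrac14$.}
\end{equation}

If $y'=(p',\rho')$ is also balanced, these facts show that
$2L_0\rho'\ge\eta\rho$, that $2L_0\rho\ge\eta\rho'$, and that the balls
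$B(p,2L_0\rho)$ and $B(p',2L_0\rho')$ meet. This bounds the distance from $y$
to $y'$, and so fixes $R$.

Now let $e$ be a unit vector at $z\in B(y,R)$. In \eqref{b3}, applied at $z$,
the points $\xi\in B(p,2L_0\rho)$ correspond to a bounded set of vectors $v$.
On this set the main term of \eqref{b3}, an inverse stereographic projection,
is bi-Lipschitz. So there is a fixed $\theta_0>0$ such that those $\xi$ in this
ball for which $\nabla b_\xi(z)$ is within $\theta_0$ of $\pm e$ lie in two
balls of radius $\eta\rho/L_0$. By \eqref{m1} and \eqref{m2}, we have
$1-db_\xi(e)^2\ge c\theta_0^2$ on a set of mass at least $\frac25$. Elsewhere
$1-db_\xi(e)^2\ge-o(1)$. The result follows from \eqref{b1}.
\end{proof}

\section{Asymptotics of the Barycenter.}

Using \eqref{FG}, identify a collar $\{\rho\le\rho_1\}$ of $M$ with a subset of
$\cC$. In this section $\rho_1$ and all constants may depend on $g$. The
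standard family and $\lambda\ge0$ are arbitrary.

\begin{proposition}\label{asym}
Uniformly as $y\to\partial M$, we have $|\nabla\cB_y(y)|=o(\rho(y)^3)$.
Consequently $\cB_y$ has a critical point within distance $o(\rho(y)^3)$ of
$y$.
\end{proposition}

\begin{proof}
The second statement follows from the first and Lemma \ref{convex}.

\smallskip
\emph{Step 1.} We compare $\cH$ with the operator
\[
\cK\psi=\int_{\partial M}k_\xi\,\psi(\xi)\,dv_\gamma(\xi),\qquad
k_\xi=\frac4{\pi^2}e^{-3b_\xi}\le C\rho^3\nu^{-6}.
\]
Since $\int_{\RR^3}(1+|x|^2)^{-3}dx=\pi^2/4$, the function $\cK\psi$ has
boundary values $\psi$. By \eqref{FG}, including the trace condition,
\begin{equation}\label{diff}
\Delta_g-\Delta_{g_0}=-\rho^5g_{(3)}^{ij}\nabla_i\nabla_j+O(\rho^4).
\end{equation}
Here $\nabla_i$ are $\gamma$-derivatives, and the error applied to a function
$h$ is at most $C\rho^4(|\nabla h|_{g_0}+|\nabla^2h|_{g_0})$. With Lemma
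\ref{bus} this gives
\begin{equation}\label{kerr}
|\Delta_{g_0}k_\xi|\le C\rho^5\nu^{-4},\qquad
|\Delta_gk_\xi|\le C\rho^5\nu^{-5}.
\end{equation}
Let $\psi_{p,\epsilon}=\epsilon/(\epsilon+d(p,\cdot))$, and suppose
$|\psi|\le C\psi_{p,\epsilon}$. Splitting the integral at $d(p,\xi)=\rho$, one
finds $\int\nu^{-m}d(p,\xi)^{-1}dv_\gamma\le C\rho^{2-m}$ for $m=4,5$. Hence
\begin{equation}\label{Kerr}
|\Delta_{g_0}\cK\psi|\le C\epsilon\rho^3,\qquad
|\Delta_g\cK\psi|\le C\epsilon\rho^2 .
\end{equation}
On $\{\rho=\rho_1\}$, both $\cH$ and $\cK$ have bounded kernels, so $\cH\psi$
and $\cK\psi$ are $O(\epsilon)$ there. Also $\Delta_g\rho^2\le-\rho^2$ for
$\rho\le\rho_1$. The maximum principle yields
\begin{equation}\label{HK}
|\cH\psi-\cK\psi|\le C\epsilon\rho^2 .
\end{equation}
Similarly, $Z=\cK1$ satisfies $|\Delta_{g_0}Z|\le C\rho^4$, and the barrier
$\rho^3-\rho^{7/2}$ gives $|Z-1|\le C\rho^3$.

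Let $e$ be a $g_0$-unit vector at $y=(p,\epsilon)$, and put
$\psi(\xi)=d(b_\xi-r)(e)$. By \eqref{b2}, $|\psi|\le C\psi_{p,\epsilon}$. Since
$k_\xi\,db_\xi=-\frac13dk_\xi$, we have
$\cK\psi(y)=-(\frac13dZ+Z\,dr)(e)$. Therefore
\begin{equation}\label{two}
d\cB_y(e)=(\cH\psi-\cK\psi)(y)-\big(\tfrac13dZ+(Z-1)\,dr\big)(e).
\end{equation}
We show that both terms on the right are $o(\epsilon^3)$.

\smallskip
\emph{Step 2.} We need two facts about a harmonic function $h$ on the upper
half-space model $\{(x,\rho)\}$ of $\HH^4$.

(a) If $|h|\le C\rho^2$, then $h=0$. Indeed, on a slab $\{\rho\le t\}$, compare
$\pm h$ with the harmonic function $C\rho^3/t+\delta(|x|^2+3\rho^2)$. Then let
$\delta\to0$ and $t\to\infty$.

(b) If $|h|\le C\rho^3$, then $h$ is a multiple of $\rho^3$. Indeed, interior
estimates give $|\partial_{x^i}h|\le C\rho^2$, so $h$ depends only on $\rho$ by
(a).

\smallskip
\emph{Step 3.} Take any sequence $(p,\epsilon,e)$ with $\epsilon\to0$. Use
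$\gamma$-normal coordinates at $p$, and dilate $(x,\rho)$ by $\epsilon^{-1}$.
Then $y$ becomes $(0,1)$, and $g$ and $g_0$ converge locally smoothly to the
hyperbolic metric. Pass to a subsequence on which $e\to e_0\partial_\rho+e'$,
and $g_{(3)}(p)$ converges to a trace-free matrix $Q$.

The functions $\epsilon^{-3}(Z-1)$ are bounded by $C\rho^3$ in the new
coordinates, and their $g_0$-Laplacians tend to zero locally uniformly. By (b),
a subsequence converges in $C^1_{loc}$ to a multiple of $\rho^3$. As
$\frac13d(\rho^3)+\rho^3dr=0$, the second term in \eqref{two} is
$o(\epsilon^3)$.

By dominated convergence and \eqref{Kerr}, $\cK\psi$ converges, locally weakly
in $W^{2,2}$, to the hyperbolic harmonic extension $h$ of
\[
\psi_\infty(\xi)=\frac{2(e_0-e'\cdot\xi)}{1+|\xi|^2}.
\]
By \eqref{diff}, \eqref{Kerr} and \eqref{HK}, a subsequence of
$\epsilon^{-3}(\cH\psi-\cK\psi)$ converges in $C^1_{loc}$ to a function $w$
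with
\[
|w|\le C\rho^2,\qquad\Delta w=\rho^5Q^{ij}\partial_i\partial_jh .
\]
Like $\psi_\infty$, the function $h$ is the sum of a radial function and an odd
function of $x$. Since $\tr Q=0$, the average of
$Q^{ij}\partial_i\partial_jh$ under $O(3)$ vanishes. The $O(3)$-average of $w$
is therefore harmonic, and so is zero by (a). In particular $w(0,1)=0$, and the
first term in \eqref{two} is $o(\epsilon^3)$.

Every sequence thus has a subsequence along which
$\epsilon^{-3}d\cB_y(e)\to0$. This proves the proposition.
\end{proof}

\section{Lower Bounds for $V$.}

We first prove Theorem \ref{T1}. By \eqref{GB}, applied to $M$ and to $N$, it
follows from the next statement.

\begin{theorem}\label{T1'}
Let $g$ be admissible, and let $\Phi$ be as in Theorem \ref{T1}. There is a
smooth map $F:M\to N$, with boundary values $\Phi$, such that $|\Jac F|\le1$
and
\begin{equation}\label{defect}
V(M)-kV(N)=\int_M(1-\Jac F).
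\end{equation}
This quantity vanishes if and only if $F$ is a Riemannian covering.
\end{theorem}

\begin{proof}
\emph{Step 1: the map.} Let $\pi:\hat M\to\bar M$ be the pullback by $\Phi$ of
the covering $\HH^4\cup\Omega\to\bar N$. Then $\Gamma$ acts on $\hat M$, and
$\Phi$ lifts to an equivariant map $\hat\Phi$, which restricts to a covering
$\partial\hat M\to\Omega$.

Brownian paths in $M$ converge to points of $\partial M$, so their lifts
converge to points of $\partial\hat M$. Let $\hat\mu_x$ be the law of the limit
for paths starting at $x$. These probability measures are equivariant, they
depend harmonically on $x$, and $\pi_*\hat\mu_x=\mu_{\pi x}$. In particular
they have no atoms, and \eqref{X} holds for them.

For $\xi\in\partial\hat M$, let $\hat b_\xi$ be the Busemann function of
$\hat\Phi(\xi)$ on $\HH^4$, normalized at a fixed origin. Put
$\hat\cB_x=\int\hat b_\xi\,d\hat\mu_x$. The image of $\hat\mu_x$ in $S^3$ has
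no atoms. So $\hat\cB_x$ is proper, and its Hessian $\Id-H$ is positive
definite, where $H=\int d\hat b_\xi\otimes d\hat b_\xi\,d\hat\mu_x$, c.f.\
\cite{DE,BCG}. Its unique critical point depends smoothly and equivariantly on
$x$, and defines $F:M\to N$. Differentiating the critical point equation gives
\[
(\Id-H)\,dF=-S,\qquad S=\int\nabla\hat b_\xi\otimes X\,d\hat\mu_x .
\]
By \eqref{CS} and \eqref{BCG}, $|\Jac F|\le1$. Where equality holds,
$H=\frac14\Id$, and $dF=-\frac43S$ is an isometry.

\smallskip
\emph{Step 2: a standard family.} Take $\gamma$ to be the pullback of a metric
in the conformal infinity of $N$. Then $\Psi(p,\rho)=(\Phi(p),\rho)$ is a
Riemannian covering from $(\cC,g_0)$ onto a collar of $N$. We use it to regard
Busemann functions locally as functions on $\cC$.

The function $u=e^{\hat b_\xi}$ satisfies $\nabla^2u=ug_0$ and $|\nabla u|=u$.
The radial part of the first equation gives $u=f/\rho+\rho\alpha$. The
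remaining equations show that $\alpha=\frac16(\Delta f+Jf)$ and that $T$,
$\beta$ and $I$ vanish. We have $f\ge0$ and $f(\xi)=0$, and we scale $u$ so
that $\alpha(\xi)=1$. Then $\nabla^2f=2\gamma+O(d^2)$, so $f$ and $d^2$ have
the same 3-jet at $\xi$.

These germs are $\Gamma$-invariant. Cutting them off away from $\xi$ gives a
standard family on $\partial M$, and we take $\lambda=0$. For a small fixed
$\delta$ and any $p$, we then have $db_\xi=d\hat b_\xi$ on the box
$\mathcal D=B(p,\delta)\times(0,\rho_1)$ for all $\xi\in\bar B(p,\delta)$. Here
$\mathcal D$ is identified with one of its lifts. We also take $\delta$ so
small that the points $p=p_1,\dots,p_k$ of $\partial M$ lying over $\Phi(p)$
are at least $3\delta$ apart.

\smallskip
\emph{Step 3: $\dist(F(x),\Psi(x))=o(\rho(x)^3)$.} Let $x=(p,\epsilon)$, and
let $\partial'\mathcal D$ be the part of $\partial\mathcal D$ inside $M$.

First, Brownian motion from $x$ hits $\partial'\mathcal D$ with probability at
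most $C\epsilon^{5/2}$. To see this, let $\zeta\ge0$ be a cutoff vanishing on
$B(p,\delta/2)$ and equal to $1$ outside $B(p,3\delta/4)$. By \eqref{kerr},
$|\Delta_g\cK\zeta|\le C\rho^3$. So for large $C'$, the function
$\cK\zeta+C'\rho^{5/2}$ is positive and superharmonic on $\mathcal D$. It is
bounded below on $\partial'\mathcal D$, and it is $O(\epsilon^{5/2})$ at $x$.

For a unit vector $e$ at $x$, put $\psi(\xi)=d(b_\xi-r)(e)$ and
$\hat\psi(\xi)=d(\hat b_\xi-r)(e)$. They agree on $\bar B(p,\delta)$. The
gradients at $\Psi(x)$ of the Busemann functions of $\HH^4$ define a
homeomorphism from $S^3$ to the unit tangent sphere. By \eqref{b3}, it sends
the boundary of the patch $\hat\Phi(B(p,\delta))$ into a cap of radius
$C\epsilon$ about $\nabla r$, and the center of the patch outside this cap. The
complement of the cap is connected, so the complement of the patch is sent into
the cap. It follows that
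\[
|\hat\psi|+|\psi\circ\pi|\le C\,\bar\psi\circ\pi\quad\text{on }\partial\hat M,
\qquad\bar\psi=\sum_{i=1}^k\psi_{p_i,\epsilon}.
\]
The set $\partial'\mathcal D$ stays away from all the $p_i$, so
$\cK\bar\psi\le C\epsilon$ on it. By \eqref{HK}, also $\cH\bar\psi\le C\epsilon$
on it.

Now $\int(\hat\psi-\psi\circ\pi)\,d\hat\mu_x$ is an expectation to which only
paths hitting $\partial'\mathcal D$ contribute. By the strong Markov property
it is $O(\epsilon^{5/2}\cdot\epsilon)$. Proposition \ref{asym} then gives
$|\nabla\hat\cB_x(\Psi(x))|=o(\epsilon^3)$.

On the unit ball about $x$, the Hessians of $b_\xi$ and $\hat b_\xi$ are
bounded, and they agree on a set of $\hat\mu_x$-measure $1-o(1)$. Thus Lemma
\ref{convex} gives $\nabla^2\hat\cB_x\ge\frac12\kappa$ on the unit ball about
$\Psi(x)$. The assertion of this step follows.

\smallskip
\emph{Step 4: volumes.} By Step 3, $F$ has boundary values $\Phi$, so it is
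proper and of degree $k$. Also $\rho(F(x))=\rho(x)(1+o(\rho^3))$. Hence
$M_\epsilon$ and $F^{-1}(N_\epsilon)$ differ by a subset of a shell
$\{|\rho-\epsilon|\le o(\epsilon^4)\}$, whose volume is $o(1)$. Since
$|\Jac F|\le1$,
\[
\int_{M_\epsilon}\Jac F=k\vol N_\epsilon+o(1).
\]
By \eqref{volexp}, $\vol M_\epsilon-k\vol N_\epsilon\to V(M)-kV(N)$. This proves
\eqref{defect}.

If \eqref{defect} vanishes, then $F$ is a local isometry by Step 1, and so a
covering, as $M$ is complete. Conversely, a Riemannian covering of positive
degree has $\Jac F=1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C}]
(i) Hitchin's formula \cite{Hi} states that
\[
\frac1{12\pi^2}\int_M(|W^+|^2-|W^-|^2)=\tau(M)-\eta_\gamma,
\]
where $\eta_\gamma$ is the eta invariant of the conformal infinity. Applied to
$N$, it gives $\eta_\gamma=\tau(N)$. The inequality now follows from
\eqref{main}. If $\chi(M)=\chi(N)$, then $\Jac F=1$, and $F$ is a Riemannian
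covering of degree one. For the last statement take $\Phi$ to be the identity.

(ii) Let $N=\HH^4/\mathbb Z$ be the hyperbolic filling, so $\chi(N)=0$. The
boundary has positive scalar curvature, so $\pi_1(\partial M)\to\pi_1(M)$ is
onto \cite{WY}. As $\pi_1(M)$ is infinite, this map is an isomorphism. Since
$\bar N$ is homotopy equivalent to a circle, the identification of the
boundaries extends to a map $\Phi$. Thus $V\ge0$. By \cite{CQY}, an AHE
4-manifold with $V>0$ and conformal infinity of positive Yamabe type has finite
fundamental group. So $V=0$, and the equality case of Theorem \ref{T1} applies.
\end{proof}

We turn to the general boundary, again for admissible $g$.

\begin{proof}[Proof of Theorem \ref{T2}]
The first inequality in \eqref{general} is invariant under constant rescaling
of $\gamma$, so assume $\ell=1$. Take the family of Lemma \ref{family}, with a
universal $\lambda$ for which \eqref{b4} holds. All constants in \S2 are then
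universal.

Let $\cC_0=\{\rho<\rho_0\}\subset\cC$. Let $\mathcal U$ be the set of $x\in M$
for which $\cB_x$ has a critical point in $\cC_0$. By Lemma \ref{convex}, this
critical point $F(x)$ is unique and non-degenerate. Hence $\mathcal U$ is open
and $F:\mathcal U\to\cC_0$ is smooth.

\smallskip
\emph{$F$ is onto.} Fix $y=(p,\rho)\in\cC_0$. The map $x\mapsto\nabla\cB_x(y)$
extends continuously to $\bar M$, with boundary values
$\xi\mapsto\nabla b_\xi(y)$. By \eqref{b2} and \eqref{b3}, if $\rho_0$ is
small, the latter map is uniformly close to a map $\partial M\to S^3$ which
collapses the complement of a ball about $p$ and has degree $\pm1$. A map
$\partial M\to\RR^4\setminus\{0\}$ which extends over $\bar M$ has degree zero.
So $\nabla\cB_x(y)=0$ for some $x\in M$.

\smallskip
\emph{The Jacobian.} At $y=F(x)$, with $\rho=\rho(y)$, put
\[
A=\nabla^2\cB_x,\qquad H=\int db_\xi\otimes db_\xi\,d\mu_x,\qquad
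h=\tr H=1+O(\rho^2),\qquad H_1=H/h .
\]
By \eqref{b1} and \eqref{b4}, we have $A=\Id-H_1+E$, where
\[
|E|\le C\rho^2,\qquad\tr E\ge\tfrac32(h-1)-C\rho^4 .
\]
Since $A\ge\kappa$, we may assume $\Id-H_1\ge\frac12\kappa$. Let
$t=|H_1-\frac14\Id|$. Then $(\Id-H_1)^{-1}=\frac43\Id+O(t)$, and so
\[
\log\det A\ge\log\det(\Id-H_1)+2(h-1)-C\rho^2t-C\rho^4 .
\]
Also $(\det H)^{1/2}=h^2(\det H_1)^{1/2}\le e^{2(h-1)}(\det H_1)^{1/2}$.
Differentiating $\nabla\cB_x(F(x))=0$ gives
$A\,dF=-\int\nabla b_\xi\otimes X\,d\mu_x$. By \eqref{CS} and \eqref{BCG2},
\begin{equation}\label{jac}
|\Jac F|\le\exp(-ct^2+C\rho^2t+C\rho^4)\le1+C'\rho^4 .
\end{equation}

\smallskip
\emph{Volumes.} By Proposition \ref{asym}, for small $\epsilon$ the set
$M\setminus M_\epsilon$ lies in $\mathcal U$, and $F$ maps it into
$\{\rho\le\epsilon'\}$, where $\epsilon'=\epsilon(1+o(\epsilon^3))$. Since $F$
is onto, $F(\mathcal U\cap M_\epsilon)$ contains $\{\epsilon'<\rho<\rho_0\}$.
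The volume form of $g_0$ is
$\rho^{-4}(1-\frac12J\rho^2+O(\rho^4))\,d\rho\,dv_\gamma$, with a universal
error. By \eqref{jac} and the area formula,
\[
\vol M_\epsilon\ge\int_{\{\epsilon'<\rho<\rho_0\}}\frac{dv_{g_0}}{1+C'\rho^4}
\ge\frac1{3\epsilon'^3}\vol_\gamma\partial M
-\frac1{2\epsilon'}\int_{\partial M}J-C\vol_\gamma\partial M,
\]
with $C$ universal. Replacing $\epsilon'$ by $\epsilon$ changes the right side
by $o(1)$. The rate of this convergence depends on $g$, but it disappears in
the limit. Comparison with \eqref{volexp} gives
$V\ge-C\vol_\gamma\partial M$. For Einstein metrics, the second inequality in
\eqref{general} follows from \eqref{GB}.
\end{proof}

\begin{remark}
Theorem \ref{T2} and Hitchin's formula give
\[
\chi(M)-\tfrac32|\tau(M)-\eta_\gamma|
\ge-\tfrac{3C}{4\pi^2}\,\ell^{-3}\vol_\gamma\partial M
\]
for every AHE filling of $\gamma$. Thus for any $M$ and $\gamma$, neither
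$M\#\,j\,\mathbb{CP}^2$ nor $M\#\,j(S^1\times S^3)$ carries an AHE metric with
conformal infinity $[\gamma]$ once $j$ is large. If $M=N$ and $[\gamma]$ is its
conformal infinity, Corollary \ref{C}(i) shows that this holds for all
$j\ge1$.
\end{remark}

\begin{remark}\label{ex}
The AdS Schwarzschild metrics show the limits of both theorems. These are the
metrics
\[
\Big(1+s^2-\frac{2m}s\Big)^{-1}ds^2+\Big(1+s^2-\frac{2m}s\Big)d\theta^2
+s^2g_{S^2(1)},\qquad s\ge s_+,\quad2m=s_++s_+^3,
\]
on $\RR^2\times S^2$, where $\theta$ has period $L=4\pi s_+/(1+3s_+^2)$. The
conformal infinity is $S^1(L)\times S^2(1)$, and direct integration gives
\[
V=\frac{8\pi^2}3\cdot\frac{s_+^2(1-s_+^2)}{1+3s_+^2}.
\]
For $s_+>1$, this is less than the value $V=0$ of the hyperbolic filling. So
the map $\Phi$ cannot be omitted from Theorem \ref{T1}, nor the hypothesis on
$\pi_1$ from Corollary \ref{C}(ii). As $s_+\to\infty$, the boundary metric is
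$\ell$-regular with $\ell$ comparable to $L$. Both $-V$ and
$\ell^{-3}\vol_\gamma\partial M$ are then comparable to $L^{-2}$. Hence
\eqref{general} is sharp up to the value of $C$.
\end{remark}

\begin{thebibliography}{99}

\bibitem{Al} P. Albin, Renormalizing curvature integrals on Poincar\'e-Einstein
manifolds, Adv. Math. 221 (2009).

\bibitem{A1} M. T. Anderson, $L^2$ curvature and volume renormalization of AHE
metrics on 4-manifolds, Math. Res. Lett. 8 (2001).

\bibitem{A2} M. T. Anderson, Einstein metrics with prescribed conformal
infinity on 4-manifolds, Geom. Funct. Anal. 18 (2008); arXiv:math/0105243.

\bibitem{BEG} T. N. Bailey, M. G. Eastwood and A. R. Gover, Thomas's structure
bundle for conformal, projective and related structures, Rocky Mountain J.
Math. 24 (1994).

\bibitem{BCG} G. Besson, G. Courtois and S. Gallot, Entropies et rigidit\'es
des espaces localement sym\'etriques de courbure strictement n\'egative, Geom.
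Funct. Anal. 5 (1995).

\bibitem{BC} S. Brendle and O. Chodosh, A volume comparison theorem for
asymptotically hyperbolic manifolds, arXiv:1305.6628.

\bibitem{CKLTY} J. S. Case, A. Khaitan, Y.-J. Lin, A. J. Tyrrell and W. Yuan,
Computing renormalized curvature integrals on Poincar\'e-Einstein manifolds,
arXiv:2404.11319.

\bibitem{CG} S.-Y. A. Chang and Y. Ge, On the problem of filling by a
Poincar\'e-Einstein metric in dimension 4, arXiv:2509.18430.

\bibitem{CQY} S.-Y. A. Chang, J. Qing and P. Yang, On the topology of
conformally compact Einstein 4-manifolds, Contemp. Math. 350 (2004).

\bibitem{CQY2} S.-Y. A. Chang, J. Qing and P. Yang, On the renormalized volumes
for conformally compact Einstein manifolds, arXiv:math/0512376.

\bibitem{CYZ} S.-Y. A. Chang, P. Yang and R. Zhang, On the Poincar\'e-Einstein
manifolds with cylindrical conformal infinity, arXiv:2509.20325.

\bibitem{CDLS} P. T. Chru\'sciel, E. Delay, J. M. Lee and D. N. Skinner,
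Boundary regularity of conformally compact Einstein metrics, J. Differential
Geom. 69 (2005).

\bibitem{Co} T. H. Colding, New monotonicity formulas for Ricci curvature and
applications I, Acta Math. 209 (2012).

\bibitem{DE} A. Douady and C. J. Earle, Conformally natural extension of
homeomorphisms of the circle, Acta Math. 157 (1986).

\bibitem{DJ} S. Dutta and M. Javaheri, Rigidity of conformally compact
manifolds with the round sphere as the conformal infinity, Adv. Math. 224
(2010).

\bibitem{Gr} C. R. Graham, Volume and area renormalizations for conformally
compact Einstein metrics, Rend. Circ. Mat. Palermo Suppl. 63 (2000).

\bibitem{GZ} C. R. Graham and M. Zworski, Scattering matrix in conformal
geometry, Invent. Math. 152 (2003).

\bibitem{GMT} M. J. Gursky, S. E. McKeown and A. J. Tyrrell, Self-dual and even
Poincar\'e-Einstein metrics in dimension four, arXiv:2407.08851.

\bibitem{Hi} N. J. Hitchin, Einstein metrics and the eta-invariant, Boll. Un.
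Mat. Ital. B (7) 11 (1997), suppl.

\bibitem{HJS} X. Hu, D. Ji and Y. Shi, Volume comparison of conformally compact
manifolds with scalar curvature $R\ge-n(n-1)$, arXiv:1309.5430.

\bibitem{LP} J. M. Lee and T. H. Parker, The Yamabe problem, Bull. Amer. Math.
Soc. 17 (1987).

\bibitem{LQS} G. Li, J. Qing and Y. Shi, Gap phenomena and curvature estimates
for conformally compact Einstein manifolds, Trans. Amer. Math. Soc. 369 (2017).

\bibitem{LW} P. Li and J. Wang, Complete manifolds with positive spectrum II,
J. Differential Geom. 62 (2002).

\bibitem{Lo} J. Loren, Sharp Yamabe bounds for spherical three-space forms via
four-dimensional Poincar\'e-Einstein compactness, arXiv:2610.18793.

\bibitem{MRS} L. Mari, M. Rigoli and A. G. Setti, On the $1/H$-flow by
$p$-Laplace approximation: new estimates via fake distances under Ricci lower
bounds, Amer. J. Math. 144 (2022).

\bibitem{MWYZ} L. Mazurowski, T. Wang, X. Yao and X. Zhou, A
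Poincar\'e-Einstein Liouville theorem and the Yamabe invariant of lens spaces,
arXiv:2611.08957.

\bibitem{MM} R. Mazzeo and R. B. Melrose, Meromorphic extension of the
resolvent on complete spaces with asymptotically constant negative curvature,
J. Funct. Anal. 75 (1987).

\bibitem{Mc} S. McCormick, Scalar curvature, volume comparison and renormalised
volume, arXiv:2612.12750.

\bibitem{WY} E. Witten and S.-T. Yau, Connectedness of the boundary in the
AdS/CFT correspondence, Adv. Theor. Math. Phys. 3 (1999).

\end{thebibliography}

\end{document}
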